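\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title[Erd\H os--Wintner Theorems in Several Bases]{Erd\H os--Wintner and Hal\'asz Theorems in Several Bases along Polynomials and Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delange's two series criterion decides when a $q$-additive function has a distribution function. We solve the corresponding problem for sums of arbitrary $q_i$-additive functions in any number of bases, evaluated at $P(n)$ or at $P(p)$, where $P$ is a polynomial of any degree and $p$ is prime. The main step is an inequality of Hal\'asz type. For pairwise multiplicatively independent bases, the mean value of $g_1(P(n))\cdots g_k(P(n))$ is exponentially small in the squared distance of the $q_i$-multiplicative functions $g_i$ from linear characters, uniformly in these functions. Consequences include a concentration inequality, a criterion for uniform distribution modulo one, and the three Gelfond problems in combined form.
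\end{abstract}

\maketitle

\section{Introduction}

The Erd\H os--Wintner theorem \cite{EW} describes the additive arithmetic functions that have a limit law, and Hal\'asz's theorem \cite{Hal} says that a multiplicative function of modulus one has mean value zero unless it is close to some $n^{i\tau}$. Neither result assumes anything about the values at primes. We look for digital results of the same generality.

Let $n=\sum_j a_jq^j$ be the $q$-ary expansion of $n$. A real function $f$ is $q$-additive if
\[
f(n)=\sum_{j\ge0}f(a_jq^j),\qquad f(0)=0,
\]
and then $g=e^{if}$ is called $q$-multiplicative. Delange \cite{De} showed that $f$ has a distribution function exactly when $\sum_j\sum_a f(aq^j)$ and $\sum_j\sum_a f(aq^j)^2$ converge. Drmota and Verwee \cite{DV} added rates of convergence and settled the Zeckendorf case (see also \cite{Ve}). These proofs rest on a product formula for the mean value of $e^{itf}$. There is no such formula when several bases occur, or when $n$ is replaced by a prime or by a polynomial value.

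These are the three situations of Gelfond's problems \cite{Ge}, which have mainly been studied for the sum of digits. Pairwise coprime bases were treated by B\'esineau \cite{Be} and Kim \cite{Kim}, squares and primes by Mauduit and Rivat \cite{MR1,MR2}, the Thue--Morse sequence along cubes by Spiegelhofer \cite{Sp2}, and polynomials in large bases in \cite{DMR1,DMuR}. Primes in two coprime bases are the subject of \cite{DMR2}, and M\"ullner and Shubin \cite{MS} recently passed to any number of coprime bases. They also report a preprint that claims a full solution of Gelfond's polynomial problem. We have not seen that preprint, and we claim no priority for the special case of digit sums. For more general functions we mention the central limit theorems of \cite{BK,Dr}, which require growth conditions, and the work of Indlekofer and K\'atai \cite{IK} in one base.

Our aim is to treat arbitrary functions in all three situations at once. The results are stated in Section~\ref{s2}. We first estimate mean values on arithmetic progressions (Section~\ref{s3}). The hardest part concerns the middle digits of $P(n)$ (Section~\ref{s4}). There we use sets with many differences and few sums to remove all digits but one short block. The low digits are handled by the circle method, and this completes the proofs (Section~\ref{s5}).

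Several ideas are borrowed. Removing digits by differencing goes back to \cite{MR1,MR2}, and its iterated form to \cite{Sp1}. Gowers norms of digital functions were estimated in \cite{Ko,FK}, and $\ell^1$-norms of their Fourier transforms in \cite{FM}. The Subspace Theorem has been used to separate bases in \cite{DMR2,Loc}.

\section{Digital Expansions in Several Bases}\label{s2}

Throughout, $q_1,\dots,q_k\ge2$ are pairwise multiplicatively independent, with $k\ge1$. This is no restriction, since functions in dependent bases can be merged into one function in a common base. We write $W$ for the product of the primes dividing $q_1\cdots q_k$. The polynomial $P\in\Z[x]$ has degree $d\ge1$ and satisfies $P(n)\ge0$ for $n\ge1$.

As usual $e(x)=e^{2\pi ix}$, $\|x\|$ is the distance to $\Z$, and $\E$ denotes an average. The positive constants $c,C$ may change from line to line. They and the implied constants may depend on $P$ and the bases, but never on the multiplicative functions.

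\subsection{The Erd\H os--Wintner theorem in several bases}

\begin{theo}\label{T1}
Let $f=f_1+\dots+f_k$, where $f_i$ is real and $q_i$-additive. The following are equivalent.
\begin{enumerate}
\item[(i)] $f(P(n))$ has a distribution function as $n$ runs through the positive integers.
\item[(ii)] $f(P(p))$ has a distribution function as $p$ runs through the primes.
\item[(iii)] There are real numbers $\gamma_i$ with $\gamma_1+\dots+\gamma_k=0$ such that, for $f_i^*(n)=f_i(n)-\gamma_in$,
\begin{equation}\label{sq}
\sum_{i=1}^k\sum_{j\ge0}\sum_{a<q_i}f_i^*(aq_i^j)^2<\infty,
\end{equation}
and the following sum has a finite limit as $x\to\infty$:
\[
A(x)=\sum_{i=1}^k\ \sum_{q_i^j\le x}\frac1{q_i}\sum_{a<q_i}f_i^*(aq_i^j).
\]
\end{enumerate}
\end{theo}

In particular, the existence of a limit law does not depend on $P$. Functions in independent bases can compensate each other only through their linear parts and their mean values.

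\begin{ex}
Let $f_1(2^j)=1/(j+1)$ and $f_2(a3^j)=-a/(2j+2)$. Neither function has a distribution function. However, $A(x)\to\frac12\log(\log3/\log2)$, so $f_1+f_2$ has one along every $P(n)$ and $P(p)$.
\end{ex}

\subsection{A Quantitative Mean Value Theorem}

For a $q$-multiplicative function $g$ (always of modulus one) put
\[
\delta_j(g)=\max_{1\le a<q}\bigl|g((a+1)q^j)-g(aq^j)g(q^j)\bigr|.
\]
All these numbers vanish exactly when $g(n)=e(\alpha n)$. For $q_i$-multiplicative functions $g_i$ we set
\[
F=g_1\cdots g_k,\qquad D(x,y)=\sum_{i=1}^k\ \sum_{x<q_i^j\le y}\delta_j(g_i)^2,\qquad D(y)=D(0,y).
\]
We shall often use two simple facts. First, $D(x,y)\ll1+\log(y/x)$ for $1\le x\le y$. Second, $F(n)e(\alpha n)$ is a product of the same kind, with the same $D$.

\begin{theo}\label{T2}
For every $\eps>0$ there is $c>0$ such that, uniformly in $g_1,\dots,g_k$ and $N$,
\[
\frac1N\sum_{n\le N}F(P(n))\ll_\eps\exp\bigl(-cD(N^{d-\eps})\bigr).
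\]
\end{theo}

The exponential dependence on $D$ cannot be improved, as the product formula shows for $k=1$, $P(n)=n$ and small values $f(aq^j)$. The implied constant is not effective, since we use the Subspace Theorem. For primes our result is somewhat less precise.

\begin{theo}\label{T3}
{\rm(a)} If $D(\infty)=\infty$, then $\sum_{p\le N}F(P(p))\log p=o(N)$.

{\rm(b)} For every $\eps>0$ there is $c>0$ such that this sum is $O_\eps(N^{1-c})$ whenever $D(N^d)\ge\eps\log N$.
\end{theo}

For $f$ as in Theorem~\ref{T1} and $1\le a<q_i$, write
\[
\Delta_{i,j,a}=f_i((a+1)q_i^j)-f_i(aq_i^j)-f_i(q_i^j).
\]
The first corollary is a digital counterpart of Ruzsa's concentration inequality \cite{Ru1}.

\begin{cor}
Uniformly in $f$, $N$, $y\in\mathbb R$ and $h>0$,
\[
\frac1N\#\{n\le N: y\le f(P(n))\le y+h\}\ll_\eps
\Bigl(1+\sum_i\sum_{q_i^j\le N^{d-\eps}}\max_a\min\{1,\Delta_{i,j,a}^2/h^2\}\Bigr)^{-1/2}.
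\]
\end{cor}

\begin{proof}
For each pair $(i,j)$ let $x_\nu$ be the largest $|\Delta_{i,j,a}|/h$. By Esseen's inequality and Theorem~\ref{T2}, the left side is $\ll\int_{-1}^1\exp(-c\sum_\nu(1-\cos tx_\nu))\,dt$. Keeping only the $x_\nu\le1$ gives a Gaussian integral. If there are $m\ge1$ other terms, keeping only those and applying H\"older's inequality gives the bound $\max_\nu\int_{-1}^1e^{-cm(1-\cos tx_\nu)}dt\ll m^{-1/2}$.
\end{proof}

Weyl's criterion gives the second one.

\begin{cor}
If $\sum_{i,j,a}\|h\Delta_{i,j,a}\|^2=\infty$ for every integer $h\ge1$, then $f(P(n))$ and $f(P(p))$ are uniformly distributed modulo one.
\end{cor}

\begin{ex}
For the sum of digits $s_q$ we have $\delta_j(e(\alpha s_q))=|1-e((q-1)\alpha)|$. Hence, if $\gcd(m_i,q_i-1)=1$ for all $i$, the vectors $(s_{q_i}(P(n))\bmod m_i)_i$ and $(s_{q_i}(P(p))\bmod m_i)_i$ are equidistributed, with a power saving in the error term.
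\end{ex}

\section{Arithmetic Progressions}\label{s3}

Let $g^{[\mu,\lambda)}$ be the part of $g$ that comes from the digits at positions $\mu\le j<\lambda$. It has period $q^\lambda$. Let $\CC$ denote complex conjugation.

We recall a standard consequence of the Cauchy--Schwarz inequality. Let $u=(u_1,\dots,u_K)$ have independent coordinates, and let $b_j(u)$ be bounded by $1$ and not depend on $u_j$. Then
\begin{equation}\label{box}
\Bigl|\E\,G(u)\prod_jb_j(u)\Bigr|^{2^K}\le\E\prod_{\omega\in\{0,1\}^K}\CC^{|\omega|}G(u^\omega),
\end{equation}
where $u^0,u^1$ are independent copies of $u$ and $u^\omega=(u_j^{\omega_j})_j$.

\subsection{One Range of Digits}

The first lemma is a variant of estimates in \cite{Ko,FK}.

\begin{lemma}\label{L1}
Let $K\ge2$ and $\mu\le\lambda'\le\lambda$. Let $y_0$ and $y=(y_1,\dots,y_K)$ be random residues modulo $q^\lambda$. Suppose that, given all their other digits, their digits at the positions in $[\mu,\lambda')$ are independent and uniform. Then, with $c,C$ depending on $q$ and $K$,
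\[
\Bigl|\E\prod_{\omega\in\{0,1\}^K}\CC^{|\omega|}g^{[\mu,\lambda)}(y_0+\omega\cdot y)\Bigr|\le\exp\Bigl(-c\sum_{\mu+C\le j\le\lambda'-2}\delta_j(g)^2\Bigr).
\]
\end{lemma}

\begin{proof}
Fix the other digits and perform the $2^K$ additions from the lowest digit upwards. The carries form a vector with entries in $[0,K]$. To a block of positions we attach a matrix, indexed by the incoming and the outgoing carry vector. Its entry is the expectation of the block's contribution to the product, times the indicator of the outgoing vector. All absolute row sums are at most $1$. Our average is bounded by the product of the maximal absolute row sums over any partition of $[\mu,\lambda')$ into blocks.

Take $b$ with $q^b>K$, the block $[j-2b,j+2)$, and $1\le a<q$. We compare two choices of the digits in this block. In the first all digits vanish. In the second they represent the numbers
\[
y_0=q^j-(K-1)q^{j-b},\qquad y_1=aq^j,\qquad y_2=\dots=y_K=q^{j-b}.
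\]
In both cases the incoming carries are absorbed in the lowest $b$ positions, with the same contribution, and no carry leaves the block. In the second case $y_0+\sum_{i\ge2}\omega_iy_i$ is less than $q^j$ unless all these $\omega_i$ are $1$, when it equals $q^j$. So the quotient of the two contributions is $\zeta^{\pm1}$, where $\zeta=g((a+1)q^j)\overline{g(aq^j)g(q^j)}$.

Since $|1+\zeta|\le2-|1-\zeta|^2/4$, every absolute row sum of this block is at most $1-c\,\delta_j(g)^2$. We use the disjoint blocks that belong to the best residue class of $j$ modulo $2b+2$.
\end{proof}

\begin{lemma}\label{L2}
For every $s\ge0$ there is $c>0$ with the following property. If $Y\ge1$, and if $1\le Q\le Y^c$, $H\ge Y^6$ and $n_\omega\ge0$ are integers, then
\[
\Bigl|\E_{0\le h_0,\dots,h_s<H}\prod_{\omega\in\{0,1\}^s}\CC^{|\omega|}F\Bigl(n_\omega+Q\Bigl(h_0+\sum_{j=1}^s\omega_jh_j\Bigr)\Bigr)\Bigr|\le e^{-cD(Y^{1/2},Y)}+O_s(Y^{-c}).
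\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is large and that $g_1$ contributes most to $D(Y^{1/2},Y)$. Write $q=q_1$. Take $\lambda$ with $Y^{1/2}\le q^\lambda\le Y^2$, and let $\lambda_i$ be minimal with $q_i^{\lambda_i}\ge q^\lambda$. The probability vectors $(\operatorname{ord}_p(q_i)\log p/\log q_i)_p$ are distinct. Hence, for some fixed $0<\kappa<\frac12$,
\begin{equation}\label{gcd}
\gcd(q^\lambda,q_i^{\lambda_i})\ll q^{(1-\kappa)\lambda}\qquad(i\ge2).
\end{equation}
Put $\mu=\lceil(1-\kappa/2)\lambda\rceil$, $\lambda'=\lfloor(1-\kappa/4)\lambda\rfloor$ and $\eta=q^{-\kappa\lambda/8}$. If $c$ is small, then $Q\le\min\{1/\eta,2^\mu\}$. Let $K=s+k+1$ and choose independent integers as follows:
\begin{itemize}
\item $u_1,\dots,u_s$ are uniform in $[0,q^\lambda)$;
\item $u_{s+1}$ is $q^\mu/\gcd(Q,q^\mu)$ times such an integer;
\item $u_{s+i}$ is $q_i^{\lambda_i}$ times such an integer, for $2\le i\le k$;
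\item $u_K$ is uniform in $[0,\eta q^\lambda/Q)$.
\end{itemize}
Replace $h_0$ by $h_0+u_1+\dots+u_K$, and $h_j$ by $h_j-u_j$ for $1\le j\le s$. This costs $O(Y^{-2})$.

A factor with $\omega_j=1$ now does not depend on $u_j$. In the factor with $\omega=0$, the part $g_1^{[0,\mu)}$ does not depend on $u_{s+1}$, and $g_i^{[0,\lambda_i)}$ does not depend on $u_{s+i}$ for $i\ge2$. In the parts $g_i^{[\lambda_i,\infty)}$, $i\ge1$, we may put $u_K=0$, since this changes them only for a proportion $O(\eta)$ of the $h_0$. By \eqref{box} and Jensen's inequality it remains to estimate
\[
\E\prod_{\omega\in\{0,1\}^K}\CC^{|\omega|}g_1^{[\mu,\lambda)}(y_0+\omega\cdot y),\qquad y_0=n_0+Q\Bigl(h_0+\sum_ju_j^0\Bigr),\quad y_j=Q(u_j^1-u_j^0).
\]

Fix $u^0$, so that $y_0,\dots,y_K$ are independent, and work modulo $q^\lambda$. The variable $y_{s+1}$ is uniform on the multiples of $q^\mu$. The variable $y_K$ is uniform on a progression of difference $Q$ and span $\asymp\eta q^\lambda$. By \eqref{gcd}, each of the others is uniform on a coset of a subgroup of index $O(Qq^{(1-\kappa)\lambda})$. For $y_0$ this holds up to $O(q^\lambda/H)$ in total variation.

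To each variable except $y_{s+1}$ we add an independent integer, uniform below the spacing of its support. The new sums $y_0+\omega\cdot y$ are uniform and have moved by $O(Qq^{(1-\kappa)\lambda})$. So the values of $g_1^{[\mu,\lambda)}$ have changed with probability $O(\eta)$. Now $y_K$ is uniform on an interval. We shrink it to a union of intervals $[bq^{\lambda'},(b+1)q^{\lambda'})$, at a further cost $O(\eta)$. Then Lemma~\ref{L1} applies.

Boundedly many of the ranges $[\mu+C,\lambda'-2]$ cover all $j$ with $Y^{1/2}<q^j\le Y$. We choose the best one.
\end{proof}

\subsection{Combining the Ranges}

A positive integer is called smooth if it divides a power of $W$. All progressions below consist of nonnegative integers.

\begin{lemma}\label{L3}
Let $Q$ be smooth and let $Y\ge2$ be an integer. There is a smooth multiple $Q'\le(QY)^C$ of $Q$, not depending on $F$, with the following property. If $\mathcal P$ is a progression with difference $Q$ and at least $Q'Y$ terms, then
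\[
|\E_{\mathcal P}F|\le\E_b\,\bigl|\E_{0\le h<Y}F(b+Qh)\bigr|\,\bigl|\E_{\mathcal P_b}F\bigr|+O(1/Y).
\]
Here $b$ runs over the first $Q'/Q$ terms of $\mathcal P$, and $\mathcal P_b=\mathcal P\cap(b+Q'\Z)$.
\end{lemma}

\begin{proof}
Let $B_i$ be the least power of $q_i$ with $B_i\ge QY^2$, and put $Q'=QB_1\cdots B_k$. Replace $F(m)$ by $\E_{h<Y}F(m+Qh)$, at a cost $O(1/Y)$. For all but a proportion $O(1/Y)$ of the $b$, the interval $(b,b+QY]$ contains no multiple of any $B_i$. For such $b$ and $m\in\mathcal P_b$ we have $F(m+Qh)=F(m)\overline{F(b)}F(b+Qh)$.
\end{proof}

Let $\mathcal F_R$ be the set of reduced fractions modulo $1$ whose denominator is at most $R$ and coprime to $W$.

\begin{prop}\label{P1}
{\rm(a)} If $I$ consists of at least $Z$ consecutive nonnegative integers, then $\E_IF\ll e^{-cD(Z^{1/8})}$.

{\rm(b)} If $R\ge2$, and the progression $\mathcal P$ has smooth difference $Q$ and at least $(QR)^C$ terms, then
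\[
\sum_{\xi\in\mathcal F_R}\bigl|\E_{m\in\mathcal P}F(m)e(-\xi m)\bigr|\ll1.
\]
\end{prop}

\begin{proof}
(a) Let $M(Z)$ be the supremum of $|\E_IF|$ over these intervals, and let $A$ be a large power of $2$. Apply Lemma~\ref{L3} with $Q=1$ and $Y=\lceil Z^{1/A}\rceil$. Then apply Lemma~\ref{L2} to each $\mathcal P_b$, with $s=0$ and $Y=Z^{1/8}$. This gives
\[
M(Z)\le M(Z^{1/A})\,e^{-cD(Z^{1/16},Z^{1/8})}+O(Z^{-c'}).
\]
Put $Z_\nu=Z^{A^{-\nu}}$ and $d_\nu=D(Z_\nu^{1/16},Z_\nu^{1/8})$, and iterate as long as $Z_\nu\ge2$. We have $\sum_{\mu\ge\nu}d_\mu\ll\log Z_\nu$. After decreasing $c$ we therefore get
\[
M(Z)\ll e^{-c\sum d_\nu}\Bigl(1+\sum_\nu Z_\nu^{-c'/2}\Bigr)\ll e^{-c\sum d_\nu}.
\]
Since $M$ is nonincreasing, we may also start from $Z^{1/2},Z^{1/4},\dots,Z^{2/A}$. The resulting ranges together cover all $q_i^j\in(1,Z^{1/8}]$, and (a) follows.

(b) Apply Lemma~\ref{L3} to $F(m)e(-\xi m)$ with $Y=\lceil R^3\rceil$. The errors add up to $O(1)$. The points $Q\xi$ are $R^{-2}$-separated modulo $1$, and so are the points $Q'\xi$. By the large sieve, each of the two factors has bounded square sum over $\xi$, for every $b$. The Cauchy--Schwarz inequality finishes the proof.
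\end{proof}

\section{The Middle Digits of Polynomial Values}\label{s4}

We treat single sums together with the bilinear sums that are needed for primes.

\begin{prop}\label{P2}
Let $0<\eps<\frac14$ and $N=N_1N_2$. Suppose that either
\begin{enumerate}
\item[(I)] $N_1=1$ and $\Phi(n)=F(P(n))$, or
\item[(II)] $N_1,N_2\ge N^\eps$ and $\Phi(n)=F(P(m_1n))\overline{F(P(m_2n))}$.
\end{enumerate}
Then, with constants depending on $\eps$,
\[
\Sigma:=\E_{m_1,m_2\le N_1}\sup_\gamma\bigl|\E_{n\le N_2}e(\gamma n)\Phi(n)\bigr|\ll\exp\bigl(-cD(N^\eps,N^{d-\eps})\bigr).
\]
\end{prop}

The proof uses three known theorems.

\smallskip\noindent\emph{Weyl's inequality} (the torus case of \cite[Theorem 8.6]{GT} and its erratum). Let $\sum\alpha_{\mathbf i}\mathbf x^{\mathbf i}$ be a real polynomial and $0<\eta<\frac12$. Suppose that the mean of $e(\sum\alpha_{\mathbf i}\mathbf x^{\mathbf i})$ over $1\le x_j\le X_j$ has modulus at least $\eta$, and that all $X_j\ge\eta^{-C}$. Then there is $1\le r\le\eta^{-C}$ with $\|r\alpha_{\mathbf i}\|\le\eta^{-C}\mathbf X^{-\mathbf i}$ for all $\mathbf i\ne0$. Here $C$ depends only on the degree and the number of variables.

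\smallskip\noindent\emph{Maynard's theorem} \cite[Theorem 1.1]{May}. Let $p_1,\dots,p_s$ be real polynomials of degree at most $d$ without constant term, and let $0<\eta_i\le1/100$. If $J\ge(\eta_1\cdots\eta_s)^{-C_d}$ and $J>C_{d,s}$, there is $1\le j<J$ with $\|p_i(j)\|\le\eta_i$ for all $i$. It is essential that $C_d$ does not depend on $s$.

\smallskip\noindent\emph{Evertse's inequality} \cite[Theorem 2]{Ev}. Let $x_1,\dots,x_s$ be integers with no vanishing nonempty subsum, and let $x_j'$ be the largest divisor of $x_j$ that is coprime to $W$. For $\eta>0$, and for $p=\infty$ or $p\mid W$,
\begin{equation}\label{ev}
|x_1+\dots+x_s|_p\gg_{s,\eta}\frac{\max_j|x_j|_p}{x_1'\cdots x_s'\,\max_j|x_j|^\eta}.
\end{equation}

\subsection{The Choice of Directions}

We fix small parameters $\sigma,\tau,\tau'$ and a large integer $z_0$, in this order. Each is chosen in terms of the preceding ones, and $1/\sigma$ is an integer. In expressions such as $X^{O(\tau)}$, $X^{O(\sigma)}$ and $O(\tau z_0)$, the constant depends only on $P$, the bases and $\eps$. Other constants may depend on all the parameters, and $N$ is large in terms of them.

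Let $B$ be a power of $q_1$ such that $X:=B^{z_0}$ lies in $[N^{\eps/2},N^{d-\eps}]$. We shall prove that
\begin{equation}\label{goal}
\Sigma\ll\exp\Bigl(-c\sum_{XB^{1/48}<q_1^j\le XB^{1/24}}\delta_j(g_1)^2\Bigr)+B^{-c}.
\end{equation}
Boundedly many such ranges cover $(N^\eps,N^{d-\eps}]$. As the bases play symmetric roles and $D(N^d)\ll\log N$, this implies Proposition~\ref{P2}.

Let $B_i$ be the least power of $q_i$ with $B_i\ge B$. A \emph{place} is a pair $(i,z)$ with $z\ge0$ and $B_i^z\le\max_{n\le N}P(n)$. Thus $z=O(z_0)$. On the values $P(n)$, $n\le N$, the function $F$ is a product, over all places, of functions of the $z$-th digit in base $B_i$. We use this product to define $\Phi(n)$ for all $n$.

The places $(1,z)$ with $-10\le z-z_0<10$ are called \emph{central}. The index $l$ is $1$ in case (I), and $1$ or $2$ in case (II). We will remove all digits of the numbers $P(m_ln)$ except the central digits for $l=1$.

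To this end we choose a finite set $\V$ of integers, called \emph{directions}, and assign a direction $v(i,z)$ to each place. For $1\le r\le d$ let $\Theta_{l,r}$ be the set of numbers
\[
v(i,z)\,v_2\cdots v_r\,B_i^{-z-1}\qquad(v_2,\dots,v_r\in\V),
\]
where $(i,z)$ runs over all places, the central ones being omitted if $l=1$. Put $\Theta_0=\{vB^{-z_0-10}:v\in\V\}$, and let $\Theta$ be the union of all these sets.

A \emph{cluster of size} $s\ge1$ is a set of numbers $\theta B_1^{e_1}\cdots B_k^{e_k}$ with $0\le e_i\le s$. Its \emph{corner} $\theta$ is a fixed product of integer powers of the $B_i$. We want $\Theta$ to fit into clusters of small total size. The tool is the following form of a construction of Haight \cite{Hai} and Ruzsa \cite{Ru2}, which is proved in the Appendix.

\begin{lemma}\label{HR}
For every $\eta>0$ there are $M\ge1$ and an $M$-periodic map $\phi:\Z\to\{0,\dots,M-1\}$ such that the numbers
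\[
z_1-\phi(z_1)-\phi(z_2)-\dots-\phi(z_r)\qquad(1\le r\le d,\ z_i\in\Z)
\]
lie in at most $\eta M$ residue classes modulo $M$.
\end{lemma}

\begin{lemma}\label{design}
Let $\tau'$ be small in terms of $\sigma$ and $\tau$. For arbitrarily large $z_0$ there is a set $\V$ of $K+1\ge3$ directions, with $K$ bounded independently of $z_0$, and an assignment $v(i,z)$ with the following properties.
\begin{enumerate}
\item[(a)] Each direction has the form $B_i^\alpha$ with $\sigma z_0\le\alpha\le7\sigma z_0$, and exponents belonging to the same $i$ differ by at least $100$. Moreover, $v(i,z)$ is a power of $B_i$, and one direction $v_0$ is assigned to no place.
\item[(b)] If $B^\alpha\in\V$, the place $(1,z)$ is not central and $v(1,z)=B^{\alpha(z)}$, then $|(z-\alpha(z))-(z_0-\alpha)|\ge10$.
\item[(c)] $\Theta$ splits into clusters of total size $O(\tau'z_0)$.
\item[(d)] $\Theta$ also splits into at most $\tau/\tau'$ clusters of total size $O(\tau z_0)$.
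\end{enumerate}
\end{lemma}

\begin{proof}
We use $2k$ levels. The levels $j>k$ are called coarse and have $\tau_j=\tau$. The others are called fine and have $\tau_j=\tau'$. For $j=2k,\dots,1$ in turn, take $M_j,\phi_j$ from Lemma~\ref{HR} with
\[
\eta=\tau_j\,(M_{j+1}\cdots M_{2k})^{-d}.
\]
Put $\ell_1=100$ and $\ell_{j+1}=M_j\ell_j$, except that $\ell_{k+1}$ is an arbitrarily large multiple of $M_k\ell_k$. Let $\Pi=M_{2k}\ell_{2k}$ and $z_0=\Pi/\sigma$. Note that $z_0/\ell_{k+1}$ does not depend on $\tau'$. The \emph{regular} directions are the numbers $B_i^{\alpha_i(z)}$, $z\in\Z$, where
\[
\alpha_i(z)=\Pi+\sum_{j\in\{i,k+i\}}\ell_j\,\phi_j(\lfloor z/\ell_j\rfloor)\in[\Pi,2\Pi).
\]

The set $\{z-\alpha_1(z):z\in\Z\}$ has period $\Pi$ and density at most $\tau'$, and it is a union of intervals $[100b,100b+100)$. So there is $\alpha'\in[4\Pi,5\Pi)$ such that $z_0-\alpha'$ has distance at least $50$ from this set. We add the two directions $B^{\alpha'}$ and $v_0=B^{\alpha'+2\Pi}$.

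Call $(1,z)$ \emph{exceptional} if $z-z_0$ is within $10$ of a difference of two values of $\alpha_1$. We put $v(1,z)=B^{\alpha'}$ at the exceptional places, and $v(i,z)=B_i^{\alpha_i(z)}$ elsewhere. Then (a) is clear. At a non-exceptional place, (b) holds by construction. At an exceptional place, (b) is trivial for $\alpha=\alpha'$. For the other $\alpha$ it follows from $|\alpha-\alpha'|\ge2\Pi$ and $|z-z_0|\le\Pi+10$.

Now consider the elements of $\Theta$ that come from non-exceptional places $(i,z)$ with a given $i$, and let $j\in\{i,k+i\}$. Fix the number of directions involved, the base of each, and which of them are the two additional ones. There are $O(1)$ possibilities. Next fix all terms of level greater than $j$. There are at most $(M_{j+1}\cdots M_{2k})^d$ possibilities. The terms of level less than $j$ change each exponent by $O(\ell_j)$. Up to another $O(\ell_j)$, what is left of the exponent of $B_i$ is
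\[
-\ell_j\bigl(z_1-\phi_j(z_1)-\dots-\phi_j(z_r)\bigr),\qquad z_1=\lfloor z/\ell_j\rfloor,\quad 1\le r\le d.
\]
By the choice of $\phi_j$, all these elements lie in $O(\tau_jz_0/\ell_j)$ clusters of size $O(\ell_j)$. We take $j=i$ for (c) and $j=k+i$ for (d).

The remaining elements come from exceptional places or from $\Theta_0$. Their number is bounded independently of $z_0$, so (c) follows for large $z_0$. If we fix only their coarse terms, we see that they lie in $O((M_{k+1}\cdots M_{2k})^{d+2})$ clusters of size $O(M_k\ell_k)$. The total size of these clusters is again bounded independently of $z_0$. Finally, the number of clusters used for (d) is bounded independently of $\tau'$, so it is at most $\tau/\tau'$ for small $\tau'$.
\end{proof}

\subsection{An Almost Invariant Weight}

Write $m=(m_1,m_2)$. Taylor's formula reads
\[
P(m_l(n+uS))=\sum_{r=0}^dx_{l,r}S^r,\qquad x_{l,r}=x_{l,r}(n,u)=(m_lu)^r\frac{P^{(r)}(m_ln)}{r!}\in\Z.
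\]
Suppressing $m$ in the notation, we define
\[
\nu(n,u)=\prod_l\prod_{r=1}^d\prod_{\theta\in\Theta_{l,r}}\bigl(\cos^2\pi\theta x_{l,r}\bigr)^{B^{6r+1}}.
\]
This is a convex combination of functions $e(\sum\vartheta_{l,r}x_{l,r})$. Here $\vartheta_{l,r}$ is an integer combination of $\Theta_{l,r}$ with coefficients of modulus at most $B^{6r+1}$. We call such combinations \emph{short}.

The pair $(n,u)$ is \emph{admissible} if $\|\theta x_{l,r}\|\le B^{-3r}$ for all $l,r$ and all $\theta\in\Theta_{l,r}$. Otherwise $\nu(n,u)\le e^{-B}$.

Let $u$ be uniform on $\{Q,2Q,\dots,UQ\}$, where $Q$ and $U\ge N^{\eps/2}$ will be fixed shortly. Whatever their values, we have for all $m,n$
\begin{equation}\label{rho}
\rho(n):=\E_u\,\nu(n,u)\ge\rho_0,\qquad\rho_0=X^{-O(\tau')}.
\end{equation}
To see this, use the clusters of Lemma~\ref{design}(c). Suppose that $\|\theta x_{l,r}\|\le B^{-ks-3d-2}$ for all $l$, all $r\ge1$, and every cluster with corner $\theta$ and size $s$. Then $\nu\ge\frac12$. By Maynard's theorem there is an integer $J=X^{O(\tau')}$ such that, for every $u_0\le U/J$, these inequalities hold for some $u=Qu_0j$ with $j<J$. Each $u$ arises at most $J$ times. So \eqref{rho} holds with $\rho_0=1/(4J^2)$.

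Put $\eta=\rho_0^2X^{-\tau'}$. A real vector $\vartheta=(\vartheta_{l,r})_{l,\,r\ge1}$ is called \emph{major} if
\[
\E_{m,n}\Bigl|\E_u\,e\Bigl(\sum_{l,r}\vartheta_{l,r}x_{l,r}\Bigr)\Bigr|\ge\eta.
\]
In that case write $u=Qu'$, square the inner average, and apply Weyl's inequality in at most five variables. The coefficient of $m_l^d\,n^{d-r}u'^r$ is a fixed nonzero integer times $Q^r\vartheta_{l,r}$. So there is $R=X^{O(\tau')}$, not depending on $Q$ or $U$, and there are integers $1\le R_0\le R$ and $b_{l,r}$, such that
\begin{equation}\label{maj}
|R_0Q^r\vartheta_{l,r}-b_{l,r}|\le RN^{-d}(N_2/U)^r.
\end{equation}
We now fix
\[
Q=W^{\lceil\log_2R\rceil},\qquad U=\lfloor N_2X^{-9\sigma}/Q\rfloor.
\]
Then $U\ge N^{\eps/2}$, and the right side of \eqref{maj} is at most $X^{O(\sigma)}N^{-d}$.

\begin{lemma}\label{freq}
Let $\vartheta$ be major.

{\rm(a)} If $\vartheta_{l,r}$ is short, then $Qb_{l,r}/R_0$ is an integer.

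{\rm(b)} Suppose that $\vartheta_{1,1}$ is a short combination plus $\sum_{v\in\V}h_vvB^{-z_0-10}$, with integers $|h_v|\le B^{22}$. Then $\|h_vB^{-10}\|\le1/B$ for all $v$.
\end{lemma}

\begin{proof}
We apply \eqref{ev} with exponent $\tau$, after clearing denominators by a power of $W$ of size $X^{O(1)}$.

(a) Collect the terms of $\vartheta_{l,r}$ according to the clusters of Lemma~\ref{design}(d), and drop the groups that vanish. Then
\[
R_0Q^r\vartheta_{l,r}-b_{l,r}=\sum_jR_0Q^rc_j\theta_j-b_{l,r},
\]
where the $\theta_j$ are corners and the $c_j$ are integers. There are at most $\tau/\tau'$ groups, so $\prod_j|R_0c_j|\le X^{O(\tau)}$. Also $|b_{l,r}|\le X^{O(\sigma)}$.

Remove a maximal vanishing subsum. By \eqref{ev} and \eqref{maj}, every remaining term has modulus at most
\begin{equation}\label{tiny}
X^{O(\sigma)}N^{-d}<1/X.
\end{equation}
Thus $b_{l,r}$ is zero or belongs to the vanishing subsum. In either case $b_{l,r}/R_0\in\Z[1/W]$. Its denominator is smooth and at most $R$, and so it divides $Q$.

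(b) Every element of $\Theta_{1,1}\cup\Theta_0$ is either a power of some $B_i$ (pure type $i$), or equals $B_i^\alpha B^{-z_0-10}$ with $i\ne1$ (mixed type $i$). We discard the elements that are integers and adjust $b=b_{1,1}$ accordingly. Then $|b|\le X^{O(\tau')}$.

Group the terms by cluster and by type. Write each group as $c_j\theta_j$, where $\theta_j$ is its smallest element and $c_j\in\Z$. The product of the nonzero numbers among $|R_0c_j|$ and $|b|$ is $X^{O(\tau)}$. A group that contains an element of $\Theta_0$ has $\theta_j\ge1/X$. By the argument leading to \eqref{tiny}, such a group is zero or belongs to a minimal vanishing subsum.

Apply \eqref{ev}, at all $p\mid W$, to a minimal vanishing subsum with one term omitted. It follows that any two of its terms have a quotient $\theta_j/\theta_{j'}$ of height $X^{O(\tau)}$. Here the term $b$ is given $\theta_j=1$.

On the other hand, multiplicative independence shows that $B_i^xB_{i'}^y$ has height at least $B^{c\max(|x|,|y|)}$ for $i\ne i'$, where $c$ depends only on the bases. Suppose that $\sigma$ is small in terms of $c$. By Lemma~\ref{design}(a), the quotient of an element of $\Theta_0$ by $1$, or by an element of another type, then has height at least $X^{c\sigma}$. Since $\tau$ is small in terms of $\sigma$, we reach the following conclusion. Each term $h_vvB^{-z_0-10}$ belongs to a vanishing sum of original, ungrouped terms, all of the same type.

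If this type is mixed, then $h_v=0$, because the exponents differ by at least $100$ and the coefficients are at most $B^{22}$. Otherwise $v=B^\alpha$, and we multiply the vanishing sum by $B^{z_0-\alpha}$. Our term becomes $h_vB^{-10}$. By Lemma~\ref{design}(a) and (b), every other term becomes an integer or has modulus at most $B^{-4}$. The number of terms is bounded, and the claim follows.
\end{proof}

Let $T=\lfloor B^{c_0}\rfloor$, where $c_0>0$ is small in terms of $K$, $d$ and $q_1$. For $t=(t_v)_{v\in\V}$ with $t_{v_0}=1$ and $1\le t_v\le T$, put $S(t)=\sum_vt_vv$. Then $uS(t)\le N_2X^{-\sigma}$. Our weight is
\[
w(n,u)=\nu(n,u)/\rho(n),\qquad\text{so that}\quad\E_uw(n,u)=1.
\]

\begin{lemma}\label{inv}
For every such $t$ and every function $\Psi$ bounded by $1$,
\[
\E_{m,n,u}\,w(n,u)\Psi(m,n+uS(t))=\E_{m,n}\Psi(m,n)+O(1/B).
\]
\end{lemma}

\begin{proof}
With $S=S(t)$ we have
\[
x_{l,r}(n\pm uS,u)=\sum_{r'\ge r}\binom{r'}rx_{l,r'}(n,u)(\pm S)^{r'-r}.
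\]
If $\theta\in\Theta_{l,r}$, then $\theta S^{r'-r}$ is an integer combination of $\Theta_{l,r'}$ with coefficients $O(T^d)$. Suppose that one of $(n,u)$ and $(n+uS,u)$ is admissible. Then the two values of $\theta x_{l,r}$ differ by $O(B^{-3r-2})$ modulo $1$, and the two values of $\log\nu$ differ by $O(1/B)$. In all cases, therefore,
\[
\nu(n+uS,u)=(1+O(1/B))\,\nu(n,u)+O(e^{-B}).
\]

Next expand $\rho(n)$ as a convex combination, as above. The vectors that are not major contribute at most $\eta$ in mean. For a major vector we use Lemma~\ref{freq}(a), \eqref{maj} and $Q\mid uS$. They show that replacing $n$ by $n+uS$ changes its phase by $O(RX^{-\sigma})$ modulo $1$. So, for each $u$,
\[
\E_{m,n}|\rho(n+uS)-\rho(n)|\ll\eta+RX^{-\sigma}\ll\rho_0^2/B.
\]
Together with \eqref{rho}, these estimates give $\E_{m,n,u}|w(n+uS,u)-w(n,u)|\ll1/B$. It remains to substitute $n$ for $n+uS$. The ends of the range contribute $O(X^{-\sigma}/\rho_0)$.
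\end{proof}

\subsection{Proof of Proposition~\ref{P2}}

Call $(m,n)$ \emph{safe} if $\|P(m_ln)/B_i^z\|\ge B^{-1/3}$ for all $l$ and all places with $z\ge1$. All but a proportion $O(B^{-c})$ of the pairs are safe. Indeed, with $H=\lfloor B^{1/4}\rfloor$, Fej\'er's kernel bounds the proportion failing at $(i,z)$ by
\[
\ll H^{-1}\sum_{|h|\le H}\bigl|\E_{m,n}\,e(hP(m_ln)/B_i^z)\bigr|.
\]
Since $B\le B_i^z\ll N^d$, Weyl's inequality shows that a term can exceed $B^{-c}$ only if $h\ll B^{Cc}$. We take $c$ small.

Let $G$ be the product of the factors at the central places. It is a step function of period $XB^{10}$, with jumps at multiples of $XB^{-10}$. Let $\tilde G$ be its Fej\'er mean of order $B^{21}$. For safe pairs, $\tilde G(P(m_1n))=G(P(m_1n))+O(B^{-2/3})$.

For each $m$, choose $\gamma$ and a factor of modulus one so that the inner average in $\Sigma$ is maximal and nonnegative. By Lemma~\ref{inv} we may insert the weight $w$, replace $n$ by $n+uS(t)$, and average over $t$. Under this weighted measure, $(n,u)$ is admissible and $(m,n+uS(t))$ is safe with probability $1-O(B^{-c})$.

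Suppose that both hold. Let $(i,z)$ be a place, not central if $l=1$, and put $v=v(i,z)$. Replacing $t_v$ by $0$ changes $P(m_l(n+uS(t)))/B_i^{z+1}$ by an integer combination of the numbers $\theta x_{l,r}$, $\theta\in\Theta_{l,r}$, with coefficients $O(T^d)$. This is $O(B^{-2})$ modulo $1$. So the digit at $(i,z)$ does not change. For $z\ge1$ this follows from safety. For $z=0$ it holds because the change in $P$ is then a multiple of $B_i$.

Thus, with an error $O(B^{-c})$, every factor except $G$ may be replaced by one that does not depend on some $t_v$, $v\ne v_0$. The character $e(\gamma(n+uS(t)))$ is also a product of such factors, since $K\ge2$. By \eqref{box} and Jensen's inequality,
\begin{equation}\label{cs}
\Sigma^{2^K}\ll\E_{t^0,t^1}\bigl|\E_{m,n,u}\,w\Psi_0\bigr|+B^{-c},
\end{equation}
where, for $y\in\Z^{\V}$,
\[
\Psi_y=\prod_{\omega\in\{0,1\}^K}\CC^{|\omega|}\tilde G\Bigl(P\bigl(m_1(n+uS(t^\omega))\bigr)+X\sum_{v\in\V}t_v^\omega y_v\Bigr).
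\]
We fix $t^0$ and $t^1$. At a cost $O(1/T)$ we may assume that $d_v:=t_v^1-t_v^0\ne0$ for all $v\ne v_0$.

Next we show that $\Psi_0$ can be replaced by an average of the $\Psi_y$. Expand $\nu$ and all copies of $\tilde G$. Then $\nu\Psi_y$ is a linear combination of terms
\[
e(\vartheta_0x_{1,0})\;e\Bigl(\sum_{l,\,r\ge1}\vartheta_{l,r}x_{l,r}\Bigr)\;e\Bigl(\sum_vh_vy_vB^{-10}\Bigr),
\]
in which $\vartheta_{1,1}$ and $(h_v)$ are related as in Lemma~\ref{freq}(b). The moduli of the coefficients add up to at most $B^{22\cdot2^K}$, which is at most $X^{\tau'}/B$ for large $z_0$.

Let $\psi$ be a Schwartz function whose Fourier transform is $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\mathcal K(y)=\prod_vB^{-1}\psi(y_v/B)$. If $\vartheta$ is major, Lemma~\ref{freq}(b) and Poisson's formula give
\[
\sum_y\mathcal K(y)\,e\Bigl(\sum_vh_vy_vB^{-10}\Bigr)=1.
\]
Each of the other terms, divided by $\rho(n)$, has mean at most $\eta/\rho_0\le X^{-\tau'}$ in modulus. Hence
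\begin{equation}\label{sm}
\E\,w\Psi_0=\E\,w\sum_y\mathcal K(y)\Psi_y+O(1/B).
\end{equation}

Finally we bound the sum over $y$ pointwise. The function $\tilde G$ is an average of translates of $G$. For real $x$ and integer $y$, the value $G(x+Xy)$ equals $g'(\lfloor x/X\rfloor+y)$ times a factor of modulus one that does not depend on $y$. Here $g'(y)=g_1(X(y\bmod B^{10}))$ is periodic and $q_1$-multiplicative.

Let $Q_1=\prod_{v\ne v_0}|d_v|\le T^K$. For $0\le j_0,j_v<\lceil B^{1/4}\rceil$ substitute
\[
y_v\mapsto y_v+\frac{Q_1}{d_v}j_v\quad(v\ne v_0),\qquad y_{v_0}\mapsto y_{v_0}+Q_1j_0-\sum_{v\ne v_0}t_v^0\frac{Q_1}{d_v}j_v.
\]
These shifts are $O(B^{1/2})$, so they change $\mathcal K$ by $O(B^{-1/2})$ in $\ell^1$. They add $Q_1(j_0+\sum_{v\ne v_0}\omega_vj_v)$ to $\sum_vt_v^\omega y_v$. We average over the $j$'s and apply Lemma~\ref{L2} to the single function $g'$, with $s=K$, difference $Q_1$ and $Y=B^{1/24}$. This is allowed because $c_0$ is small.

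Since $\sum_y|\mathcal K(y)|\ll1$, the sum over $y$ is bounded by the right side of \eqref{goal}. As $\E w=1$, the estimate \eqref{goal} now follows from \eqref{cs} and \eqref{sm}.\qed

\subsection{Proof of Theorem~\ref{T3}(b)}

If $D(N^d)\ge\eps\log N$, then $D(N^{\eps'},N^{d-\eps'})\ge\frac\eps2\log N$ for all small $\eps'$ and large $N$. Case (I) of Proposition~\ref{P2} gives
\begin{equation}\label{pow}
\sup_\gamma\Bigl|\sum_{n\le N}e(\gamma n)F(P(n))\Bigr|\ll N^{1-c_1}.
\end{equation}
We use Vaughan's identity with both parameters equal to $N^{c_1/4}$. In the type I sums the modulus is at most $N^{c_1/2}$. We detect the divisibility condition and the range of summation by additive characters, and \eqref{pow} gives the bound $N^{1-c_1/2+o(1)}$.

In the type II sums both variables exceed $N^{c_1/4}$ and the coefficients are $N^{o(1)}$. Split $m$ into ranges $(M,2M]$, apply the Cauchy--Schwarz inequality in $n$, and complete the sum over $n$. This leads to case (II) with $N_1=2M$ and $N_2=N/M$, which again saves a power of $N$.\qed

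\section{The Low Digits of Polynomial Values}\label{s5}

It remains to study functions for which $D(N^d)$ is at most a small multiple of $\log N$.

\subsection{A Transfer to Progressions}

\begin{lemma}\label{l1}
For every $\eta>0$ there are $b$ and $C_\eta$ such that, for all multiples $\lambda$ of $b$,
\[
g^{[0,\lambda)}(m)=\sum_{h<q^\lambda}c_he(hm/q^\lambda),\qquad\sum_h|c_h|\le q^{\eta\lambda}\exp\Bigl(C_\eta\sum_{j<\lambda}\delta_j(g)^2\Bigr).
\]
\end{lemma}

\begin{proof}
We have $c_h=\prod_{l<\lambda/b}\gamma_l(hq^{lb-\lambda})$, where $\gamma_l(x)=\E_{u<q^b}\,g(uq^{lb})e(-ux)$. Summing over the digits of $h$ from the top, we get $\sum|c_h|\le\prod_l\Gamma_l$, where
\[
\Gamma_l=\max_x\sum_{a<q^b}|\gamma_l(x+aq^{-b})|.
\]
Let $\delta$ be the largest $\delta_j(g)$ with $lb\le j<(l+1)b$. Then $g(uq^{lb})=g(q^{lb})^u+O_b(\delta)$ for $u<q^b$. The usual bound for the Dirichlet kernel gives $\Gamma_l\le Cb+O_b(\delta)\le2Cb\exp(O_b(\delta^2))$. Now choose $b$ with $2Cb\le q^{\eta b}$.
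\end{proof}

We treat integers and primes together. For integers put $\lambda(n)=\lambda_0(n)=1$, and let $G(a/r)$ be the mean of $e(aP(n)/r)$ over all residues modulo $r$. For primes let $\lambda(n)$ be $\log n$ on primes and $0$ elsewhere, and let $\lambda_0(n)$ be $W/\varphi(W)$ if $\gcd(n,W)=1$ and $0$ otherwise. In this case $G(a/r)$ is the mean over the reduced residues. In both cases $G(a/r)\ll r^{-c}$ for $\gcd(a,r)=1$, see \cite{Hua}.

Let $\beta>0$ be small, and put
\[
R=N^\beta,\qquad Q=W^{\lceil\log_2R\rceil},\qquad H=\lfloor N^d/(QR^2)\rfloor,
\]
\[
F_n(\xi)=\E_{0\le h<H}\,F(P(n)+Qh)\,e\bigl(-\xi(P(n)+Qh)\bigr).
\]
We divide $[1,N]$ into intervals $J$ of length $\asymp N/R^5$.

\begin{prop}\label{P3}
For every small $\beta>0$ there is $0<\eps_0\le\beta$ with the following property. If $N$ is large, $D(N^d)\le\eps_0\log N$ and $1\le T\le R$, then
\[
\E_{n\le N}\lambda(n)F(P(n))=\sum_{\xi\in\mathcal F_T}G(\xi)\,\E_{n\le N}\lambda_0(n)F_n(\xi)+O(T^{-c}+\mathcal E).
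\]
Here $\mathcal E=R^{-c}$ for integers and $\mathcal E=e^{-c/\beta}$ for primes. The constants do not depend on $\beta$.
\end{prop}

\begin{proof}
Put $S(\theta)=\E_{n\le N}\lambda(n)e(\theta P(n))$. We use the classical estimates of Weyl and, for primes, of Vinogradov and Harman \cite{Har}. They give $\kappa=\kappa(d)\in(0,1)$ such that $|S(\theta)|\le R^{-\kappa}$, unless $|\theta-a/r|\le RN^{-d}$ for some $r\le R$. By Lemma~\ref{l1}, if $\eps_0$ is small, we can write $F(m)=\sum_\theta c_\theta e(\theta m)$ on $[0,CN^d]$ with $\sum|c_\theta|\le R^{\kappa/2}$.

Consider
\[
\mu(\theta)=\sum_{\xi\in\mathcal F_R}\E_{h<H}\,e((\theta-\xi)Qh).
\]
The points $Q\xi$ are $R^{-2}$-separated, so all terms but one are $O(R^2/H)$. Hence $\mu(\theta)\ll1$. Every fraction $a/r$ with $r\le R$ lies in $\mathcal F_R+Q^{-1}\Z$. So $\mu(\theta)=1+O(1/R)$ if $|\theta-a/r|\le RN^{-d}$. It follows that $S(\theta)=S(\theta)\mu(\theta)+O(R^{-\kappa})$ for all $\theta$, and therefore
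\begin{equation}\label{sharp}
\E_{n\le N}\lambda(n)F(P(n))=\E_{n\le N}\lambda(n)\sum_{\xi\in\mathcal F_R}e(\xi P(n))F_n(\xi)+O(R^{-\kappa/2}).
\end{equation}
By Proposition~\ref{P1}(b),
\begin{equation}\label{wiener}
\sum_{\xi\in\mathcal F_R}|F_n(\xi)|\ll1.
\end{equation}

On a cell $J\cap(n_0+Q\Z)$ each $F_n(\xi)$ varies by $O(R^{-3})$, and $\mathcal F_R$ has at most $R^2$ elements. We claim that the mean of $\lambda(n)e(\xi P(n))$ on the cell is $\lambda_0(n_0)G(\xi)+O(\mathcal E)$, uniformly in $\xi=a/r\in\mathcal F_R$. For integers this is clear.

For primes we use Gallagher's prime number theorem (\cite{Ga}, \cite[Lemma 4.3]{MV}). It gives, for $\gcd(b,Qr)=1$,
\[
\sum_{p\in J,\ p\equiv b\,(Qr)}\log p=\frac{|J|}{\varphi(Qr)}\bigl(1-\theta_J\chi(b)+O(e^{-c/\beta})\bigr),\qquad0\le\theta_J\le1.
\]
The term with $\chi$ occurs only if there is an exceptional real primitive character $\chi$ whose conductor divides $Qr$. That conductor tends to infinity with $N$, and its odd part is squarefree. So it has a prime factor $p_0\to\infty$, which must divide $r$.

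In the mean of $\chi(b)e(\xi P(b))$ over the reduced residues $b\equiv n_0\bmod Q$, the factor belonging to $p_0$ is $O(p_0^{-1/2})$. If $p_0^2\nmid r$, this is Weil's bound. Otherwise only the classes with $p_0\mid P'(b)$ contribute. This proves the claim.

We insert the claim into \eqref{sharp} and sum the errors by \eqref{wiener}. By \eqref{wiener} again, the fractions with $r>T$ contribute $O(T^{-c})$.
\end{proof}

\begin{lemma}\label{hensel}
Let $t\ge1$ and $W^{2t}\mid Q$. All but a proportion $O(2^{-t/d})$ of the classes $n_0\bmod W^t$ have the following property. Let $n$ be uniform on $J\cap(n_0+W^t\Z)$ and let $h$ be uniform on $[0,H)$. Then, up to $O(1/R)$ in total variation, $P(n)+Qh$ is uniform on the part of $P(\min J)+[0,QH)$ that lies in one residue class modulo a divisor of $W^{2t}$.
\end{lemma}

\begin{proof}
We discard $n_0$ if $p^t\mid P'(n_0)$ for some $p\mid W$. Factoring $P'$ over $\overline{\mathbb Q}_p$ shows that this removes a proportion $O(2^{-t/d})$. For the remaining classes and $p\mid W$,
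\[
P(n_0+p^ty)=P(n_0)+p^tP'(n_0)\,(y+p\,P_1(y)),\qquad P_1\in\Z_p[y].
\]
The map $y\mapsto y+pP_1(y)$ permutes the residues modulo every power of $p$. So $P(n)\bmod Q$ is uniform on one class modulo a divisor of $W^{2t}$, up to $O(Q/|J|)$. Finally, $P$ varies by $O(QH/R^3)$ on $J$.
\end{proof}

\subsection{Proof of Theorems~\ref{T2} and \ref{T3}(a)}

Suppose first that $D(N^d)\le\eps_0\log N$, and put $D'=D(N^{1/16})$. We apply Lemma~\ref{hensel} and detect the residue class by additive characters. Since $QH\ge N^{1/2}$, Proposition~\ref{P1}(a) gives
\[
\E_{n\le N}\lambda_0(n)F_n(\xi)\ll2^{-t/d}+R^{-1}+W^{2t}e^{-cD'}.
\]
In Proposition~\ref{P3} there are at most $T^2$ such terms. Choose $t=1+\lfloor c_1D'\rfloor$ and $T=e^{c_2D'}$, with $c_1$ small and $c_2$ much smaller. We obtain
\begin{equation}\label{low}
\E_{n\le N}\lambda(n)F(P(n))\ll\exp\bigl(-cD(N^{1/16})\bigr)+\mathcal E.
\end{equation}
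If $D(N^d)>\eps_0\log N$, the left side is $O(N^{-c})$ with constants depending on $\beta$, by \eqref{pow} and Theorem~\ref{T3}(b).

For primes, let $N\to\infty$ and then $\beta\to0$. This proves Theorem~\ref{T3}(a).

For integers fix $\beta$. Since $D'\ll\log N$, both cases give the bound $\exp(-cD(N^{1/16}))$. Proposition~\ref{P2} gives the bound $\exp(-cD(N^\eps,N^{d-\eps}))$. We may assume that $\eps\le1/16$, and then the smaller of the two bounds proves Theorem~\ref{T2}.\qed

\subsection{Proof of Theorem~\ref{T1}}

We choose $n\le N$ with probability proportional to $\lambda(n)$. For primes this differs from the uniform choice by $o(1)$ in total variation. So (i) and (ii) can be treated together.

We first show that \eqref{sq} alone implies that
\begin{equation}\label{centred}
\sum_if_i^*(P(n))-A(N^d)\quad\text{converges in distribution.}
\end{equation}
Fix $i$ and $x\in\mathbb R$. Let $f_{i,y}^*$ be the part of $f_i^*$ that comes from the positions with $q_i^j>y$, and let $A_{i,y}$ be the corresponding part of $A(N^d)$. For $F=e(xf_{i,y}^*)$ we have $D(\infty)<\infty$, so Proposition~\ref{P3} applies for every small $\beta$. In what follows $o(1)$ refers to $N\to\infty$ followed by $y\to\infty$.

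Take $q_i^L\asymp N^d$ larger than all values $P(n)+Qh$. On $[0,q_i^L)$ the digits are independent. So \eqref{sq} gives
\[
\E_{m<q_i^L}|F(m)-e(xA_{i,y})|^2=o(1).
\]
Now use Lemma~\ref{hensel} with $t$ fixed, and discard the $n\le\eta N$. Apart from a mass $O(2^{-t/d}+\eta+1/R)$, the law of $P(n)+Qh$ for uniform $n$ and $h$ is at most $C(t,\eta)$ times the uniform law on $[0,q_i^L)$. Since $t$ and $\eta$ are arbitrary, we get for each fixed $\xi$
\[
\E_{n\le N}\lambda_0(n)F_n(\xi)=e(xA_{i,y})\mathbf 1_{\xi=0}+o(1).
\]
In Proposition~\ref{P3} we can take $T$ arbitrarily large and $\beta$ arbitrarily small. Hence the characteristic function of $f_{i,y}^*(P(n))-A_{i,y}$ is $1+o(1)$. In other words, this variable is $o(1)$ in probability.

The contribution of the positions with $q_i^j\le y$ is a periodic function of $n$. It therefore has a limit law, along the integers and along the primes. Now \eqref{centred} follows, because the space of probability laws is complete in the L\'evy metric. In particular, (iii) implies (i) and (ii).

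Conversely, assume (i) or (ii). The characteristic function of the limit does not vanish near $0$. By Theorem~\ref{T2} or Theorem~\ref{T3}(a), applied to $g_i=e(xf_i)$, we have
\[
\sum_{i,j,a}\|x\Delta_{i,j,a}\|^2<\infty
\]
for all small $x>0$. A real sequence $(b_j)$ with $\|xb_j\|\to0$ for all small $x>0$ tends to zero \cite[Appendix A]{DV}. It follows that $\sum\Delta_{i,j,a}^2<\infty$.

So the numbers $\eta_{i,j}=f_i(q_i^{j+1})-q_if_i(q_i^j)=\sum_a\Delta_{i,j,a}$ are square summable, and $\gamma_i=\lim_jq_i^{-j}f_i(q_i^j)$ exists. With this choice of $\gamma_i$,
\[
f_i^*(q_i^j)=-\sum_{l\ge0}\frac{\eta_{i,j+l}}{q_i^{l+1}},\qquad f_i^*(aq_i^j)=af_i^*(q_i^j)+\sum_{1\le a'<a}\Delta_{i,j,a'}.
\]
This gives \eqref{sq}, and hence \eqref{centred}.

By the Cauchy--Schwarz inequality, $A(N^d)=O(\sqrt{\log N})$. So $f(P(n))$ can be tight only if $\gamma_1+\dots+\gamma_k=0$. Then both $f(P(n))$ and $f(P(n))-A(N^d)$ converge in distribution, which forces $A(N^d)$ to converge. The terms of $A$ tend to zero, so $A(x)$ converges as well.\qed

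\begin{rem}
Three questions are left open. We do not know whether Theorem~\ref{T2} holds with $\eps=0$, or whether its full strength persists along the primes. It would also be of interest to admit Zeckendorf and Cantor expansions among the bases. For general Cantor systems a new idea seems to be needed, since Lemma~\ref{design} relies on the fact that multiplication by $B_i$ shifts the digits.
\end{rem}

\section*{Appendix}

We prove Lemma~\ref{HR} by Ruzsa's argument \cite{Ru2}.

\begin{proof}
We show by induction on $s=0,\dots,d$ that $M$ and $\phi:\Z/M\Z\to\Z/M\Z$ can be chosen with the following property. The values
\[
z_1-\phi(z_1)-\dots-\phi(z_r),\qquad1\le r\le d,
\]
for which at most $s$ of the residues $z_i$ are distinct form a set $E_s$ of density at most $s\eta/d$. For $s=0$ this set is empty, and we take $M=1$.

Given $M$ and $\phi$, choose distinct primes $p_{a,u}>dM$, for $a\bmod M$ and $1\le u\le d$, whose reciprocals add up to at most $\eta/d$. Put $M'=M\prod p_{a,u}$. Define $\phi'$ by $\phi'(z)\equiv\phi(z)\bmod M$ and
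\[
\phi'(z)\equiv\begin{cases}u^{-1}z&\text{if }z\equiv a\bmod M,\\0&\text{otherwise}\end{cases}\pmod{p_{a,u}}.
\]
Consider residues $z_1,\dots,z_r$ modulo $M'$, at most $s+1$ of them distinct. If two distinct ones agree modulo $M$, the value lies in $E_s$ modulo $M$. Otherwise let $a=z_1\bmod M$, and let $u$ be the number of $i$ with $z_i=z_1$. Then the value is divisible by $p_{a,u}$. So the density has increased by at most $\eta/d$. The case $s=d$ is the lemma.
\end{proof}

\end{document}
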